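\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\low}{in}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\reg}{\mathrm{reg}}

\title[Integrable systems from arbitrary Slodowy slices]{Integrable systems on arbitrary Slodowy slices and their hyperk\"ahler manifolds}
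\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a complex semisimple group and $S$ the Slodowy slice of an arbitrary $\mathfrak{sl}_2(\C)$-triple. We show that the hyperk\"ahler manifold $G\times S$ has a canonical integrable system of rank $\rk(G)$, whose Hamiltonians always extend to a completely integrable system of regular functions. Crooks and Rayan proved this for regular triples. The main step is that every Slodowy slice carries a polynomial completely integrable system, which can be chosen to lift to the finite $W$-algebra. We also prove that, for every regular shift, the Mishchenko--Fomenko fibres meet each adjoint orbit isotropically. This gives a classification-free proof of Elashvili's conjecture.
\end{abstract}

\maketitle

\section{Introduction}

A Hamiltonian system with non-abelian symmetry often has more first integrals than can be put in involution, and its invariant manifolds are then isotropic rather than Lagrangian. The following two notions, the second due to Fernandes, Laurent-Gengoux, and Vanhaecke \cite{FLV}, describe this situation. We use the holomorphic versions given in \cite{CR}.

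\begin{definition}
Let $X$ be a holomorphic symplectic manifold and let $r\leq\frac12\dim X$. An \emph{integrable system of rank $r$} on $X$ is a list of $\dim X-r$ holomorphic functions, with differentials independent on a dense open set, whose first $r$ members Poisson-commute with all members. It is \emph{completely integrable} if $r=\frac12\dim X$.
\end{definition}

\begin{definition}
An \emph{abstract integrable system of rank $r$} on $X$ is an $r$-dimensional holomorphic foliation whose tangent bundle is locally spanned by Hamiltonian vector fields of first integrals of the foliation.
\end{definition}

If $X$ is an irreducible Poisson variety of maximal rank $2d$, a completely integrable system on $X$ will mean $\dim X-d$ algebraically independent functions in involution. No larger number is possible.

Bielawski \cite{Bielawski} attached a hyperk\"ahler manifold $G\times S$ to each $\mathfrak{sl}_2(\C)$-triple in the Lie algebra $\g$ of a complex semisimple group $G$, where $S\subseteq\g$ is the Slodowy slice of the triple. For a \emph{regular} triple, Crooks and Rayan \cite{CR} showed that the moment map $\Phi:G\times S\to\g$ defines an abstract integrable system of rank $\rk(G)$. They obtained completely integrable systems by pulling back those of Mishchenko and Fomenko \cite{MF}, and Abe and Crooks \cite{AC} later related these to the Toda lattice. Our goal is to remove the regularity hypothesis.

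For any other triple, the functions pulled back along $\Phi$ are too few. The missing ones should come from the quotient $(G\times S)/G=S$, which carries a polynomial Poisson bracket that is in general nonlinear. One is thus led to ask whether every Slodowy slice has a polynomial completely integrable system. Dinar \cite{Dinar} studied this question and answered it for the distinguished orbits $D_{2j}(a_{j-1})$, $B_{2j}(a_j)$, $F_4(a_2)$, $E_6(a_3)$, $E_8(a_2)$, and $E_8(a_4)$; the regular and subregular cases are immediate. In type $A$ one has the Gelfand--Tsetlin subalgebras of finite $W$-algebras \cite{FMO}. We know of no earlier result that covers all triples.

\subsection{Structure and statement of results}
Section \ref{Sec: Background} collects background material. In Section \ref{Sec: Canonical} we construct a canonical abstract integrable system of rank $\rk(G)$ on $\Phi^{-1}(\g_{\reg})$, and show that it extends to no larger open subset of $G\times S$ (Theorem \ref{Thm: Canonical}). This part is elementary.

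Section \ref{Sec: Fibres} shows that, for every regular $\beta\in\g$, the fibres of the Mishchenko--Fomenko map $F_\beta$ meet every adjoint orbit isotropically. Hence $F_\beta$ is completely integrable on \emph{every} orbit (Corollary \ref{Cor: MF}). This was known for regular orbits \cite{CRR,PY}, for closed orbits \cite{PY}, and for all orbits when $\beta$ is generic \cite{PY}. The last of these results rests on Elashvili's conjecture, which had been verified using the classification of nilpotent orbits \cite{Yakimova,deGraaf,CM}. Our argument is uniform and implies that conjecture.

Sections \ref{Sec: Slices} and \ref{Sec: Systems} contain the main results. They hold for every $G$ and every triple, and we write $m=\frac12(\dim S+\rk(G))$.
\begin{itemize}
\item The slice $S$ carries a completely integrable system of $m$ homogeneous polynomials. Each symplectic leaf of $S$ also carries a polynomial completely integrable system (Theorem \ref{Thm: Slices} and Corollary \ref{Cor: Leaves}).
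\item The finite $W$-algebra of the triple contains $m$ commuting elements with algebraically independent symbols (Theorem \ref{Thm: Quantum}).
\item The Hamiltonians of the canonical system on $G\times S$ belong to a completely integrable system of regular functions (Theorem \ref{Thm: Main}).
\end{itemize}

Several ideas are borrowed. The isotropy argument is modelled on the proofs that the global nilpotent cone of a Hitchin system is Lagrangian \cite{Laumon,Ginzburg,BKV}. The passage from $\g$ to a formal neighbourhood in $S$ is a variant of the Carath\'eodory--Jacobi--Lie theorem for Poisson manifolds \cite{LMV}. The passage from power series to polynomials is a version of Ziglin's lemma \cite{Ziglin}.

We do not prove that the system on $S$ can always be chosen with equidimensional fibres. We obtain this under an extra hypothesis in Corollary \ref{Cor: Flat}, and discuss the general case in Section \ref{Sub: Open}.

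\section{Background}\label{Sec: Background}

\subsection{Lie-theoretic preliminaries}
Throughout, $G$ is a connected, simply-connected complex semisimple group, and
$$\ell:=\rk(G),\qquad b:=\tfrac12(\dim G+\ell).$$
The Killing form $\langle\cdot,\cdot\rangle$ identifies $\g$ with $\g^*$ and gives the bracket $\{u,v\}(x)=\langle x,[\nabla u(x),\nabla v(x)]\rangle$. We write $\Orb(x)$ for the adjoint orbit of $x$ and $Z_\g(x)$ for its centralizer. The set $\g_{\reg}$ of \emph{regular} elements is defined by $\dim Z_\g(x)=\ell$. The Kirillov--Kostant--Souriau form $\varpi$ on an orbit is normalized by
\begin{equation}\label{Eq: KKS}
\varpi_x([\zeta,x],v)=-\langle\zeta,v\rangle,\qquad \zeta\in\g,\ v\in T_x\Orb(x).
\end{equation}
Its pullback under $a\mapsto\Ad_a(x_0)$ is the form $d\langle x_0,a^{-1}da\rangle$ on $G$.

Fix homogeneous free generators $f_1,\ldots,f_\ell$ of $\C[\g]^G$ and put $\chi=(f_1,\ldots,f_\ell)$.

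\begin{theorem}[Kostant \cite{Kostant}]\label{Thm: Kostant}
Each fibre of $\chi$ is a finite union of adjoint orbits, exactly one of which is regular. The vectors $\nabla f_i(x)$ lie in $Z_\g(x)$, and they are linearly independent if and only if $x$ is regular.
\end{theorem}

Since orbits have even dimension, it follows that $\g\setminus\g_{\reg}$ has codimension at least two.

Fix a Borel subgroup $B$ with unipotent radical $U$ and Lie algebra $\mathfrak b=\mathfrak t\oplus\mathfrak u$. Grothendieck's simultaneous resolution is an isomorphism over $\g_{\reg}$ (see \cite[Sect. 4.7]{Slodowy}). In other words, if $x\in\g_{\reg}$ and $t\in\mathfrak t$ satisfy $\chi(x)=\chi(t)$, then there is a unique $gB\in G/B$ with
\begin{equation}\label{Eq: Grothendieck}
\Ad_{g^{-1}}(x)\in t+\mathfrak u,
\end{equation}
and $(x,t)\mapsto gB$ is a morphism of varieties.

For $\beta\in\g$, let $F_\beta:\g\to\C^b$ be the map whose components are the directional derivatives $\partial_\beta^jf_i$ with $1\leq i\leq\ell$ and $0\leq j<\deg f_i$. By Taylor's formula, $F_\beta(x)$ determines $\chi(x+\lambda\beta)$ for all $\lambda\in\C$.

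\begin{theorem}[Mishchenko--Fomenko \cite{MF}]\label{Thm: MF}
The components of $F_\beta$ Poisson-commute. They are algebraically independent if $\beta$ is regular semisimple.
\end{theorem}

\subsection{Arbitrary $\mathfrak{sl}_2(\C)$-triples and Slodowy slices}\label{Sub: Slices}
Let $\xi,h,\eta\in\g$ satisfy $[h,\xi]=2\xi$, $[h,\eta]=-2\eta$, and $[\xi,\eta]=h$. The zero triple is allowed. Set
$$S:=\xi+Z_\g(\eta),\qquad n:=\dim S,\qquad m:=\tfrac12(n+\ell),\qquad k:=\tfrac12\dim\Orb(\xi).$$
Let $\g_j$ be the $j$-eigenspace of $\ad_h$. For $c\in\C^*$, let $\kappa_c$ act on $\g_j$ as multiplication by $c^{2-j}$. This map is $c^2$ times an inner automorphism of $\g$. It fixes $\xi$, and its weights on $Z_\g(\eta)$ are at least $2$. It therefore contracts $S$ to $\xi$ as $c\to0$, and gives $\C[S]$ a positive grading, called the Kazhdan grading. The word \emph{homogeneous} will refer to this grading for functions on $S$.

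The following facts can be found in \cite{GG}. The slice is transverse to every orbit that it meets. For $\phi\in\C[S]$ and $x\in S$, there is a unique $y_\phi\in\g$ such that $\langle y_\phi,\cdot\rangle$ restricts to $d_x\phi$ on $Z_\g(\eta)$ and $[y_\phi,x]\in Z_\g(\eta)$. The formula
\begin{equation}\label{Eq: Transverse}
\{\phi,\psi\}(x)=\langle x,[y_\phi,y_\psi]\rangle
\end{equation}
defines the \emph{transverse Poisson bracket} on $\C[S]$, which is homogeneous of degree $-2$ and vanishes at $\xi$. Its symplectic leaves are the connected components of the sets $S\cap\Orb$, with the restricted forms $\pm\varpi$. Its maximal rank is thus $n-\ell$, so a completely integrable system on $S$ has $m$ members. The $f_i|_S$ are homogeneous Casimirs, and they are algebraically independent by transversality.

\subsection{The hyperk\"ahler varieties $G\times S$}
Put $M:=G\times S$. Using right translation, we write tangent vectors at $(g,x)$ as pairs $(y,z)\in\g\oplus Z_\g(\eta)$. The holomorphic symplectic form of Bielawski's hyperk\"ahler structure is
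\begin{equation}\label{Eq: Omega}
\omega\big((y,z),(y',z')\big)=\langle y,z'\rangle-\langle y',z\rangle-\langle x,[y,y']\rangle
\end{equation}
(see \cite{Bielawski} and \cite[Sect. 2.3]{CR}). Define
$$\Phi:M\to\g,\quad (g,x)\mapsto-\Ad_{g^{-1}}(x),\qquad\qquad \pi:M\to S,\quad(g,x)\mapsto x.$$
By \cite[Sect. 2.3]{CR}, $\Phi$ is an equivariant moment map for the action $a\cdot(g,x)=(ga^{-1},x)$. Note that $f_i\circ\Phi=\pm f_i\circ\pi$.

\section{A canonical abstract integrable system}\label{Sec: Canonical}

For a non-regular triple the fibres of $\Phi$ are too large to be isotropic. We replace them by the fibres of $(\Phi,\pi)$.

\begin{proposition}\label{Prop: Pair}
The maps $\Phi$ and $\pi$ are Poisson submersions, and functions pulled back along $\Phi$ Poisson-commute with those pulled back along $\pi$. At $(g,x)$ we have
$$\ker d\Phi\cap\ker d\pi=Z_\g(x)\oplus\{0\},$$
and the Hamiltonian vector field of $f_i\circ\pi$ is $(\nabla f_i(x),0)$.
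\end{proposition}

\begin{proof}
We have $d\Phi(y,z)=\Ad_{g^{-1}}([y,x]-z)$. This map is surjective by transversality, and the formula also gives the common kernel. As an equivariant moment map, $\Phi$ is Poisson, and its components commute with the $G$-invariant functions $\phi\circ\pi$. By \eqref{Eq: Omega}, the vector $X_\phi=(y_\phi,[y_\phi,x])$ satisfies $\omega(X_\phi,\cdot)=d(\phi\circ\pi)$. Hence $\omega(X_\phi,X_\psi)=\langle y_\phi,[y_\psi,x]\rangle$, which equals \eqref{Eq: Transverse}. Finally, $y_\phi=\nabla f_i(x)$ when $\phi=f_i|_S$.
\end{proof}

Let $M^\circ:=\Phi^{-1}(\g_{\reg})=G\times(S\cap\g_{\reg})$. Since $\Phi$ is a submersion, $M\setminus M^\circ$ has codimension at least two.

\begin{theorem}\label{Thm: Canonical}
The connected components of the fibres of $(\Phi,\pi)$ form an abstract integrable system of rank $\ell$ on $M^\circ$. This foliation does not extend to any larger open subset of $M$. One has $M^\circ=M$ if and only if the triple is regular, in which case the system is that of Crooks and Rayan.
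\end{theorem}

\begin{proof}
By Proposition \ref{Prop: Pair} and Theorem \ref{Thm: Kostant}, the kernel of $d(\Phi,\pi)$ has constant dimension $\ell$ on $M^\circ$. It is spanned by the Hamiltonian vector fields $X_1,\ldots,X_\ell$ of the first integrals $f_i\circ\pi$. This proves the first claim.

Suppose that the foliation extends to a foliation $\mathcal F$ of an open set $M'\supsetneq M^\circ$. By continuity, $X_1\wedge\cdots\wedge X_\ell$ is a section of the line bundle $\Lambda^\ell T\mathcal F$. Its zero set is $M'\setminus M^\circ$, which is nonempty and has codimension at least two. This is impossible.

If $M^\circ=M$, then $\xi\in S$ is regular. Conversely, if $\xi$ is regular, then $S$ lies in $\g_{\reg}$ and meets each regular orbit once \cite{Kostant}. Thus $M^\circ=M$, and $\Phi$ determines $\pi$.
\end{proof}

\section{The fibres of argument shift systems}\label{Sec: Fibres}

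\subsection{A formula for the symplectic form of an orbit}
Let $Z$ be a complex manifold and let $t\in\mathfrak t$. Suppose that $x:Z\to\g$ and $\gamma:Z\to G/B$ are holomorphic maps satisfying \eqref{Eq: Grothendieck} at each point, with $\gamma=gB$. Choosing local holomorphic lifts $g$ of $\gamma$, we set
$$\Omega(x,\gamma):=d\langle x,dg\,g^{-1}\rangle.$$
Replacing $g$ by $gv$, with $v$ taking values in $B$, adds $\langle t,dv\,v^{-1}\rangle$ to $\langle x,dg\,g^{-1}\rangle$. This $1$-form is closed, because $\langle t,\cdot\rangle$ is a character of $\mathfrak b$. Hence $\Omega(x,\gamma)$ is a well-defined holomorphic $2$-form on $Z$.

\begin{lemma}\label{Lem: Form}
If $x(Z)$ lies in one adjoint orbit, then $\Omega(x,\gamma)=x^*\varpi$.
\end{lemma}

\begin{proof}
Choose a point $x_0\in\mathfrak b$ of the orbit. Working on a small connected open set, write $x=\Ad_a(x_0)$ with $a$ holomorphic, and put $g=ag'$. Then
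$$\langle x,dg\,g^{-1}\rangle=\langle x_0,a^{-1}da\rangle+\langle x_0,dg'\,g'^{-1}\rangle.$$
The first term has differential $x^*\varpi$, so we must show that the second is closed. On a dense open subset, $g'$ takes values in a single Bruhat cell. There we may write $g'=u\dot wv$, where $\dot w$ is constant and $u,v$ are holomorphic with values in $U,B$. Thus
$$dg'\,g'^{-1}=du\,u^{-1}+\Ad_{g'}(v^{-1}dv).$$
We have $\langle x_0,\mathfrak u\rangle=0$ and $\Ad_{g'^{-1}}(x_0)=\Ad_{g^{-1}}(x)\in t+\mathfrak u$. The second term therefore equals $\langle t,v^{-1}dv\rangle$, which is closed.
\end{proof}

\subsection{Isotropy of the fibres}
Let $-s$ be the lowest eigenvalue of $\ad_h$. For the zero triple we have $S=\g_{-s}=\g$, and the next theorem then applies to any regular $\beta$.

\begin{theorem}\label{Thm: Isotropy}
Let $\beta\in\g_{-s}$ be such that $\xi+\beta$ is regular, and let $\Orb$ be any adjoint orbit. If $F_\beta$ is constant on a smooth irreducible locally closed subvariety $Z\subseteq S\cap\Orb$, then $Z$ is isotropic in $\Orb$.
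\end{theorem}

\begin{proof}
We may replace $Z$ by a dense open subset. For $\lambda\neq0$, choose $c\in\C^*$ with $c^{s+2}\lambda=1$. For each $x\in S$ we then have
\begin{equation}\label{Eq: Limit}
\kappa_c(x+\lambda\beta)=\kappa_c(x)+\beta\longrightarrow\xi+\beta\qquad\text{as }\lambda\to\infty.
\end{equation}
In particular, $x+\lambda\beta$ is regular when $|\lambda|$ is large.

The value $\chi(x+\lambda\beta)$ does not depend on $x\in Z$. Hence
$$\{(\lambda,t)\in\C\times\mathfrak t:\chi(t)=\chi(x+\lambda\beta)\}$$
is a curve that is independent of $x\in Z$, and its projection to $\C$ is finite and surjective. Let $C$ be the normalization of a component that dominates $\C$. It comes with a finite surjective map $\lambda:C\to\C$ and a map $t:C\to\mathfrak t$.

Applying \eqref{Eq: Grothendieck} to the pair $(x+\lambda(p)\beta,t(p))$ defines a rational map $\gamma$ from $Z\times C$ to $G/B$. Since $Z\times C$ is smooth and $G/B$ is projective, the indeterminacy locus of $\gamma$ has dimension less than $\dim Z$. After shrinking $Z$, we may therefore assume that $\gamma$ is defined on all of $Z\times C$. Condition \eqref{Eq: Grothendieck} is closed, so it holds everywhere. We obtain $2$-forms
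$$\Omega_p:=\Omega\big(x+\lambda(p)\beta,\gamma(\cdot,p)\big)$$
on $Z$ that depend holomorphically on $p\in C$.

Fix $x\in Z$ and $v,w\in T_xZ\subseteq Z_\g(\eta)$, and consider the holomorphic function $\theta(p):=\Omega_p(v,w)$ on $C$. Suppose that $\lambda=\lambda(p)$ is large. Near $x+\lambda\beta$, the set $Z+\lambda\beta$ consists of regular elements in one fibre of $\chi$, and so lies in one orbit. Lemma \ref{Lem: Form} and \eqref{Eq: KKS} give
$$\theta(p)=\varpi_{x+\lambda\beta}(v,w)=c^{-2}\,\varpi_{\kappa_c(x)+\beta}(\kappa_cv,\kappa_cw).$$
For $y$ near the regular element $\xi+\beta$, the operator $\ad_y$ has constant rank, so its smallest nonzero singular value is bounded below. By \eqref{Eq: KKS}, the forms $\varpi_y$ are then uniformly bounded for a fixed norm on $\g$. Since $\kappa_cv$ and $\kappa_cw$ are $O(|c|^2)$, it follows from \eqref{Eq: Limit} that $\theta(p)=O(|c|^2)$.

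Thus $\theta$ tends to zero at infinity on $C$, and the maximum principle gives $\theta=0$. At a point $p$ with $\lambda(p)=0$, Lemma \ref{Lem: Form} gives $\theta(p)=\varpi_x(v,w)$. Hence $\varpi_x(v,w)=0$.
\end{proof}

\subsection{Some consequences}

\begin{corollary}\label{Cor: MF}
Let $\beta\in\g_{\reg}$, and let $\Orb$ be any adjoint orbit. Every fibre of $F_\beta|_\Orb$ has dimension at most $\frac12\dim\Orb$, and some $\frac12\dim\Orb$ components of $F_\beta$ form a completely integrable system on $\Orb$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{Thm: Isotropy}, for the zero triple, to the smooth locus of each component of a fibre. This bounds the fibre dimension. Hence $F_\beta(\Orb)$ has dimension at least $\frac12\dim\Orb$, and Theorem \ref{Thm: MF} completes the proof.
\end{proof}

\begin{remark}
By Bolsinov's criterion (\cite{Bolsinov}; see \cite[Lem. 2.1]{PY}), complete integrability of $F_\beta$ on $\Orb(x)$ forces the Lie algebra $Z_\g(x)$ to have index $\ell$. This equality is Elashvili's conjecture. Also, each fibre of $F_\beta$ meets only finitely many orbits, so the corollary recovers Moreau's theorem that $F_\beta$ is flat \cite{Moreau}.
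\end{remark}

\begin{corollary}\label{Cor: Flat}
Suppose that $\xi+\beta$ is regular for some $\beta\in\g_{-s}$. The algebra generated by the components of $F_\beta|_S$ then contains a completely integrable system $\varphi=(\varphi_1,\ldots,\varphi_m)$ of homogeneous polynomials. The map $\varphi:S\to\C^m$ is flat, and its components include a completely integrable system on each symplectic leaf.
\end{corollary}

\begin{proof}
The components of $F_\beta|_S$ are homogeneous, and they Poisson-commute by \cite[Sect. 3]{Dinar}. Each fibre of $F_\beta|_S$ meets finitely many leaves. By Theorem \ref{Thm: Isotropy}, it meets a leaf $L$ in dimension at most $\frac12\dim L\leq n-m$. The algebra in question therefore has dimension exactly $m$. Let $\varphi$ be a homogeneous system of parameters for it. Each fibre of $\varphi$ is a finite union of fibres of $F_\beta|_S$, and so obeys the same bounds. Both assertions follow, since an equidimensional map between smooth varieties is flat.
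\end{proof}

The hypothesis holds for all the distinguished orbits treated in \cite{Dinar}. However, shifting $S$ along $\g_{-s}$ cannot work in general. For the minimal orbit of $\mathfrak{sl}_4(\C)$ one has $m=6$, while a nonzero $\beta\in\g_{-s}$ has rank one and yields at most five independent functions. The next section proceeds differently.

\section{Integrable systems on Slodowy slices}\label{Sec: Slices}

We will reduce a Mishchenko--Fomenko system on $\g$ to a system of power series on $S$, and then take lowest order terms.

\subsection{Lowest order terms}
By a \emph{cone} we mean a closed irreducible subvariety $Y\subseteq S$ that is stable under all $\kappa_c$. We write $\C[[Y]]=\prod_{j\geq0}\C[Y]_j$ for its completed local ring at $\xi$. For a subalgebra $\mathcal B\subseteq\C[[Y]]$, let $\low(\mathcal B)$ be the span of the lowest nonzero homogeneous components of its elements. This is a graded subalgebra of $\C[Y]$. The dimension of $\low(\mathcal B)_{\leq N}$ equals that of the image of $\mathcal B$ modulo terms of degree greater than $N$.

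\begin{lemma}\label{Lem: Growth}
Let $Y$ be a cone.
\begin{enumerate}
\item[(i)] Let $\mathcal B\subseteq\C[[Y]]$ be generated by finitely many elements of the maximal ideal $\mathfrak m$. Suppose that the quotient of $\C[[Y]]$ by these elements has dimension at most $\dim Y-r$. Then there is an $\epsilon>0$ with $\dim\low(\mathcal B)_{\leq N}\geq\epsilon N^r$ for all $N$.
\item[(ii)] If $\mathcal A\subseteq\C[Y]$ is a graded subalgebra of transcendence degree $r$, then $\dim\mathcal A_{\leq N}=O(N^r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By prime avoidance, $r$ generic linear combinations $u_1,\ldots,u_r$ of the generators are part of a system of parameters of $\C[[Y]]$. Let $\mathfrak q$ be the ideal generated by that system. Parameters are analytically independent \cite[Thm. 14.5]{Matsumura}. Hence, if the lowest term of a nonzero polynomial $\psi\in\C[X_1,\ldots,X_r]$ has degree $j$, then $\psi(u)\notin\mathfrak m\mathfrak q^j$. In particular, the polynomials of degree at most $j$ embed in $\C[[Y]]/\mathfrak q^{j+1}$.

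The ideal $\mathfrak q$ contains a power of $\mathfrak m$. So there is an integer $e$, independent of $j$, such that $\mathfrak q^{j+1}$ contains every series whose terms all have degree greater than $e(j+1)$. Therefore $\dim\low(\mathcal B)_{\leq e(j+1)}\geq\binom{j+r}{r}$ for all $j$.

(ii) Here $\mathcal A$ need not be finitely generated. Choose a transcendence basis $a_1,\ldots,a_r\in\mathcal A$. Let $Y'\subseteq Y$ be an irreducible closed subvariety of dimension $r$ that dominates $\C^r$ under $(a_1,\ldots,a_r)$. A nonzero $u\in\mathcal A$ is algebraic over $\C[a_1,\ldots,a_r]$, and so divides a nonzero element of that ring. Hence $u|_{Y'}\neq0$, and $\mathcal A$ embeds in $\C[Y']$. Elements of $\mathcal A_{\leq N}$ have degree at most $N$ in linear coordinates on $S$. The restrictions of such polynomials to $Y'$ span a space of dimension $O(N^r)$.
\end{proof}

\subsection{A formal integrable system}\label{Sub: Formal}
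Let $\C[[\g]]$ be the completed local ring of $\g$ at $\xi$. Weinstein's splitting theorem \cite{Weinstein} gives an isomorphism of complete Poisson algebras
\begin{equation}\label{Eq: Splitting}
\C[[\g]]\cong\C[[V]]\,\widehat\otimes\,\C[[S]],
\end{equation}
where $V$ is a symplectic vector space of dimension $2k$. What follows applies to any such isomorphism. Let $z_1,\ldots,z_n$ be homogeneous linear coordinates on $S$ centred at $\xi$.

Choose a regular semisimple $\beta$. By Corollary \ref{Cor: MF}, some $k$ components of $F_\beta|_{\Orb(\xi)}$ have independent differentials at some point. After conjugating $\beta$, we may assume that this point is $\xi$. Let $F_1,\ldots,F_b$ be the components of $F_\beta-F_\beta(\xi)$, and let $P_1,\ldots,P_k$ be the chosen ones among them.

The bracket of $S$ vanishes at $\xi$, so \eqref{Eq: Splitting} identifies $V^*$ with $T_\xi^*\Orb(\xi)$. The images $p_1,\ldots,p_k\in V^*$ of the $d_\xi P_i$ are thus independent and in involution. Complete them to a Darboux basis $p_1,\ldots,p_k,q_1,\ldots,q_k$. Then $\{P_i,q_j\}(\xi)=\delta_{ij}$, and $(q,z,P)$ is a system of formal coordinates on $\g$. It follows that
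$$\C[[\g]]=\C[[S]]\oplus(q_1,\ldots,q_k,P_1,\ldots,P_k).$$
Let $\rho:\C[[\g]]\to\C[[S]]$ be the resulting projection, which is a ring homomorphism.

\begin{proposition}\label{Prop: Formal}
The series $\rho(F_1),\ldots,\rho(F_b)$ Poisson-commute. If $Y$ is a cone and a Poisson subvariety of $S$, of maximal rank $2d$, then
$$\dim\C[[Y]]/\big(\rho(F_1),\ldots,\rho(F_b)\big)\leq d.$$
\end{proposition}

\begin{proof}
Let $F$ and $F'$ be two of the $F_j$. By the definition of $\rho$, there are series $u_i,v_i,u_i',v_i'$ with
$$F-\sum_iu_iP_i=\rho(F)+\sum_iv_iq_i,\qquad F'-\sum_iu'_iP_i=\rho(F')+\sum_iv'_iq_i.$$
Since $F$, $F'$, and the $P_i$ commute, the bracket of the two left-hand sides lies in the ideal $(P)$. The $q_i$ commute with one another and with $\C[[S]]$, so the bracket of the two right-hand sides is congruent to $\{\rho(F),\rho(F')\}$ modulo $(q)$. Therefore $\{\rho(F),\rho(F')\}\in\C[[S]]\cap(q,P)=0$.

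For the second claim, let $I\subseteq\C[[\g]]$ be generated by the ideal of $Y$ in $\C[S]$. It is a Poisson ideal. Put
$$T:=\C[[\g]]/\big(I+(F_1,\ldots,F_b)\big).$$
The $P_i$ are among the $F_j$, so the ring in the statement is $T/(q_1,\ldots,q_k)$.

We first bound $\dim T$. By \eqref{Eq: Splitting}, the minors of size $2k+2d+1$ of the Poisson tensor of $\g$ lie in $I$. Hence $T$ is a quotient of the completed local ring of a scheme supported on
$$\{x\in\g:F_\beta(x)=F_\beta(\xi),\ \dim\Orb(x)\leq2k+2d\}.$$
This set meets finitely many orbits, so Corollary \ref{Cor: MF} gives $\dim T\leq k+d$.

The derivations $\{P_i,\cdot\}$ descend to $T$, and the matrix $(\{P_i,q_j\})$ is invertible. Taking $T$-linear combinations, we obtain derivations $D_i$ of $T$ with $D_i(q_j)=\delta_{ij}$. In characteristic zero, the minimal primes of a Noetherian algebra are stable under all derivations \cite[Sect. 3.3]{Dixmier}. Since $D_1(q_1)=1$, no minimal prime contains $q_1$, and so $\dim T/(q_1)\leq\dim T-1$. The derivations $D_2,\ldots,D_k$ descend to $T/(q_1)$, and we may repeat the argument. After $k$ steps we get $\dim T/(q_1,\ldots,q_k)\leq d$.
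\end{proof}

\subsection{Polynomial integrable systems}

\begin{theorem}\label{Thm: Slices}
For every $\mathfrak{sl}_2(\C)$-triple, $S$ carries a completely integrable system $\varphi_1,\ldots,\varphi_m$ of homogeneous polynomials, with $\varphi_i=f_i|_S$ for $i\leq\ell$. More generally, every cone $Y\subseteq S$ that is a Poisson subvariety carries a completely integrable system of homogeneous polynomials.
\end{theorem}

\begin{proof}
Let $2d$ be the maximal rank of $Y$, and let $\mathcal B\subseteq\C[[Y]]$ be generated by the images of the $\rho(F_j)$. It is Poisson-commutative by Proposition \ref{Prop: Formal}. Since the bracket is homogeneous, $\low(\mathcal B)$ is Poisson-commutative as well. Proposition \ref{Prop: Formal} and Lemma \ref{Lem: Growth}(i) give
\begin{equation}\label{Eq: Growth}
\dim\low(\mathcal B)_{\leq N}\geq\epsilon N^{\dim Y-d}.
\end{equation}
By Lemma \ref{Lem: Growth}(ii), $\low(\mathcal B)$ has transcendence degree at least $\dim Y-d$. A transcendence basis consisting of homogeneous elements is the required system.

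For $Y=S$ we have $\dim Y-d=m$. Adjoining the Casimirs $f_i|_S$ to $\low(\mathcal B)$ preserves commutativity, and we may choose a homogeneous transcendence basis that begins with them.
\end{proof}

\begin{corollary}\label{Cor: Leaves}
Every symplectic leaf $L$ of $S$ carries a completely integrable system consisting of restrictions of polynomials.
\end{corollary}

\begin{proof}
Put $2d=\dim L$, and let $Y$ be the closure of $\bigcup_c\kappa_c(L)$. The $\kappa_c$ permute the leaves, so $Y$ is a cone and a Poisson subvariety of maximal rank $2d$. Its dimension is $2d$ or $2d+1$. Let $\varphi:Y\to\C^{\dim Y-d}$ be the dominant map provided by Theorem \ref{Thm: Slices}. If $\dim Y=2d$, then $L$ is dense in $Y$ and we are done. Otherwise, homogeneity shows that $\C^*\cdot\varphi(L)$ is dense in $\C^{d+1}$. Hence $\dim\varphi(L)\geq d$, so $d$ components of $\varphi$ are independent on $L$.
\end{proof}

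\subsection{Quantization}
Let $\W$ be the finite $W$-algebra of the triple, with its Kazhdan filtration $K_\bullet\W$. Then $\gr\W=\C[S]$ as graded Poisson algebras, and $\W$ has central elements with symbols $f_1|_S,\ldots,f_\ell|_S$ \cite{Premet,GG}. Consider the Rees algebra and its completion,
$$\W_\hbar=\bigoplus_{j\geq0}\hbar^jK_j\W,\qquad\W_\hbar^\wedge=\prod_{j\geq0}\hbar^jK_j\W.$$
Let $\U_\hbar$ be the $\C[\hbar]$-algebra generated by $\g$ with relations $xy-yx=\hbar^2[x,y]$. Let $\U_\hbar^\wedge$ be its completion at the maximal ideal given by $\xi$ and $\hbar=0$. Finally, let $\mathbf A_\hbar^\wedge$ be the completion at the origin of the algebra generated by $V^*$ with relations $uv-vu=\hbar^2\{u,v\}$. These completed algebras are $\hbar$-adically complete and have no $\hbar$-torsion. We need two known results.

\begin{theorem}[Losev {\cite[Sect. 3.3]{Losev1}, \cite[Sect. 2.3]{Losev2}}]\label{Thm: Losev}
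There is an isomorphism of topological $\C[[\hbar]]$-algebras $\U_\hbar^\wedge\cong\mathbf A_\hbar^\wedge\,\widehat\otimes_{\C[[\hbar]]}\W_\hbar^\wedge$.
\end{theorem}

\begin{theorem}[Rybnikov {\cite[Thm. 1]{Rybnikov}}]\label{Thm: Rybnikov}
If $\beta$ is regular semisimple, then the components of $F_\beta$ are the symbols of commuting elements of the enveloping algebra of $\g$.
\end{theorem}

\begin{theorem}\label{Thm: Quantum}
For every $\mathfrak{sl}_2(\C)$-triple, there are commuting elements $H_1,\ldots,H_m\in\W$ whose symbols form a completely integrable system on $S$ beginning with $f_1|_S,\ldots,f_\ell|_S$.
\end{theorem}

\begin{proof}
Modulo $\hbar$, Theorem \ref{Thm: Losev} gives a splitting \eqref{Eq: Splitting}. We apply Section \ref{Sub: Formal} to this splitting, and regard the $q_i\in V^*$ as elements of $\mathbf A_\hbar^\wedge$. By Theorem \ref{Thm: Rybnikov}, the $F_j$ lift to commuting elements $\widehat F_j\in\U_\hbar$. Let $\widehat P_i$ be the lifts of the $P_i$ among them, and let $\mathcal A$ be the $\C[\hbar]$-algebra generated by the $\widehat F_j$.

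Every element of $\U_\hbar^\wedge$ has a unique expansion
$$\sum_{\mu,\nu\in\mathbb N^k}q^\mu\,w_{\mu\nu}\,\widehat P^\nu,\qquad w_{\mu\nu}\in\W_\hbar^\wedge.$$
Indeed, this holds modulo $\hbar$ because $(q,z,P)$ are formal coordinates, and it then follows from $\hbar$-adic completeness and the absence of $\hbar$-torsion. The $q_i$ commute with one another, as do the $\widehat P_i$. Hence the elements with $w_{00}=0$ form the subspace
$$J:=\sum_iq_i\,\U_\hbar^\wedge+\sum_i\U_\hbar^\wedge\,\widehat P_i.$$
Let $\widehat\rho:\U_\hbar^\wedge\to\W_\hbar^\wedge$ be the projection along $J$. It reduces to $\rho$ modulo $\hbar$.

We have $\W_\hbar^\wedge J\subseteq J$, since $\W_\hbar^\wedge$ commutes with the $q_i$. We also have $J\mathcal A\subseteq J$, since $\mathcal A$ commutes with the $\widehat P_i$. For $a,a'\in\mathcal A$ it follows that
$$aa'\equiv\widehat\rho(a)\,a'\equiv\widehat\rho(a)\,\widehat\rho(a')\pmod J.$$
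Thus $\widehat{\mathcal B}:=\widehat\rho(\mathcal A)$ is a commutative $\C[\hbar]$-subalgebra of $\W_\hbar^\wedge$. Its image modulo $\hbar$ is the algebra $\mathcal B\subseteq\C[[S]]$ generated by the $\rho(F_j)$. The lowest homogeneous components of the elements of $\widehat{\mathcal B}$ span a commutative graded subalgebra $\low(\widehat{\mathcal B})\subseteq\W_\hbar$. Setting $\hbar=1$ gives a commutative subalgebra $\mathcal C\subseteq\W$.

It remains to estimate the size of $\mathcal C$. Let $E_N$ be the image of $\widehat{\mathcal B}$ modulo terms of degree greater than $N$, so that $\dim E_N=\dim\low(\widehat{\mathcal B})_{\leq N}$. Reduction modulo $\hbar$ maps $E_N$ onto a space of dimension $\dim\low(\mathcal B)_{\leq N}$. Multiplication by $\hbar$ embeds $E_{N-1}$ in the kernel of this map. Moreover, $\low(\widehat{\mathcal B})_N$ embeds in $\mathcal C\cap K_N\W$. Using \eqref{Eq: Growth} for $Y=S$, we obtain
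$$\dim(\gr\mathcal C)_{\leq N}\geq\dim\low(\widehat{\mathcal B})_N=\dim E_N-\dim E_{N-1}\geq\dim\low(\mathcal B)_{\leq N}\geq\epsilon N^m.$$
By Lemma \ref{Lem: Growth}(ii), the Poisson-commutative algebra $\gr\mathcal C$ has transcendence degree $m$. Now adjoin the centre of $\W$ to $\mathcal C$. Choose a homogeneous transcendence basis of the associated graded algebra that begins with the $f_i|_S$, and lift it.
\end{proof}

\section{Some integrable systems on $G\times S$}\label{Sec: Systems}

\subsection{Completing the canonical system}
By \cite{GG}, $M$ is a twisted cotangent bundle over the quotient of $G$ by a unipotent subgroup, so it has Lagrangian fibrations unrelated to $\Phi$. The point of the next theorem is that its systems contain the canonical Hamiltonians $f_i\circ\Phi$.

\begin{theorem}\label{Thm: Main}
Let $S$ be the Slodowy slice of any $\mathfrak{sl}_2(\C)$-triple. For each
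$$r\in\{\ell,\ m,\ b,\ \tfrac12\dim(G\times S)\},$$
the variety $G\times S$ carries an integrable system of rank $r$ that consists of regular functions and begins with $f_1\circ\Phi,\ldots,f_\ell\circ\Phi$. In particular, these $\ell$ functions belong to a completely integrable system.
\end{theorem}

\begin{proof}
At a point of $M^\circ$, let $E_\Phi$ and $E_\pi$ be the spaces of covectors pulled back along $\Phi$ and $\pi$. By Proposition \ref{Prop: Pair}, they have dimensions $\dim G$ and $n$, and their sum has codimension $\ell$. Their intersection therefore has dimension $\ell$, and it is spanned by the $d(f_i\circ\Phi)$. Consequently, if $(f_i,u_j)$ is an algebraically independent list on $\g$ and $(f_i|_S,v_j)$ is one on $S$, then
\begin{equation}\label{Eq: List}
(f_i\circ\Phi,\ u_j\circ\Phi,\ v_j\circ\pi)
\end{equation}
has independent differentials on a dense open subset of $M$.

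For the $u_j$, take either $\dim G-\ell$ linear functions that complete the $f_i$ to a transcendence basis, or the remaining $b-\ell$ components of $F_\beta$ with $\beta$ regular semisimple. For the $v_j$, take either $n-\ell$ coordinates that complete the $f_i|_S$ to a transcendence basis, or the polynomials $\varphi_{\ell+1},\ldots,\varphi_m$ of Theorem \ref{Thm: Slices}. By Proposition \ref{Prop: Pair}, the $f_i\circ\Phi$ commute with every member of \eqref{Eq: List}. So do the pullbacks of the components of $F_\beta$ and of the $\varphi_j$, when they occur. Let $r$ be the number of these distinguished members, and list them first. The four choices give the following counts.
$$
\begin{array}{c|c|c|c}
u_j&v_j&\text{length of \eqref{Eq: List}}&r\\ \hline
\text{linear}&\text{coordinates}&\dim G+n-\ell&\ell\\
\text{linear}&\varphi_j&\dim G+m-\ell&m\\
F_\beta&\text{coordinates}&b+n-\ell&b\\
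F_\beta&\varphi_j&b+m-\ell&b+m-\ell
\end{array}
$$
In each row the last two entries add up to $\dim G+n=\dim M$, as required.
\end{proof}

For a regular triple one has $m=\ell$, and these systems reduce to the two constructed in \cite[Sect. 4]{CR}.

\subsection{The remaining question}\label{Sub: Open}
One would like to choose the system of Theorem \ref{Thm: Slices} so that $\varphi:S\to\C^m$ is flat and is completely integrable on all leaves at once. In Corollary \ref{Cor: Leaves} the system depends on the leaf. Corollary \ref{Cor: Flat} achieves both properties when $\xi+\g_{-s}$ contains a regular element, but we have not been able to do so for all triples.

The formal system of Proposition \ref{Prop: Formal} does have a zero fibre of the expected dimension. The difficulty is that this property can be lost on taking lowest order terms. For example, consider the commuting functions
$$p_0q_0+p_1q_1+p_2q_2,\qquad q_0p_1+(p_1q_1)^2,\qquad q_0p_2+(p_2q_2)^2$$
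on the symplectic space $\C^6$. Their common zero set has dimension three, while their quadratic parts all vanish on the four-dimensional set $\{q_0=p_1q_1+p_2q_2=0\}$. A proof of flatness for all slices would therefore need more than the results of Section \ref{Sec: Slices}.

\end{document}
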